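\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\prob}{Prob}
\newcommand{\Lm}{\mathcal{L}_{\mathrm{sys}}^{\mathrm{fill}}}
\newcommand{\Ls}{\mathcal{L}_{1}^{\mathrm{fill}}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Shortest filling geodesics on random surfaces]{A law of large numbers for shortest filling geodesics on random hyperbolic surfaces}
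\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the length of a shortest filling closed multi-geodesic on a Weil--Petersson random hyperbolic surface of genus $g$, divided by $g$, converges to a constant, in probability and in all moments. The length of a shortest single filling closed geodesic, divided by $g$, converges in probability to the same constant. We prove the corresponding convergence in probability for the Brooks--Makover model. The geometric step is to show that, on expander surfaces with few short loops, the filling length is determined up to $o(g)$ by the local statistics of sets of tangent vectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite union of closed geodesics \emph{fills} a closed hyperbolic surface when every complementary region is a disk. Such systems enter Thurston's construction of pseudo-Anosov maps \cite{Th} and Kerckhoff's solution of the Nielsen realization problem \cite{Ke}. Their lengths in large genus have been studied in \cite{WX,DS,GWWa,GWWu}.

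Let $\sM_g$ be the moduli space of closed hyperbolic surfaces of genus $g$. For $X\in\sM_g$, write $\Lm(X)$ for the least length of a filling closed multi-geodesic, and $\Ls(X)\ge\Lm(X)$ for the least length of a single filling closed geodesic. Gao, Wang and Wang \cite{GWWa} computed the minimum of $\Lm$ over $\sM_g$. It is asymptotic to $8\arccosh(\sqrt2)\,g\approx7.05g$. Gao, Wang and Wu \cite{GWWu} proved that
\begin{equation}\label{e:GWW}
\pi(g-1)+\mathrm R(X)\le\Lm(X)\le300g+12\mathrm R(X),
\end{equation}
where $\mathrm R(X)$ is the sum of $\log(1/\ell(\gamma))$ over the closed geodesics of length less than $1$. They deduced that on a Weil--Petersson random surface $\Lm/g$ lies between $7$ and $300+o(1)$ with high probability, and that each of its moments stays bounded. In the Brooks--Makover model with $2N$ triangles they placed $\Lm/N$ between $7/2$ and $6$. These results give the order of growth, but leave open whether the ratios converge. We show that they do.

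\subsection{Random hyperbolic surfaces}
Let $\prob^g_{\mathrm{WP}}$ and $\E^g_{\mathrm{WP}}$ denote probability and expectation for the normalized Weil--Petersson volume on $\sM_g$. Our main result is the following.

\begin{theorem}\label{t:WP}
There is a constant $c_{\mathrm{WP}}\in[8\arccosh\sqrt2,\,16]$ such that for every $\eps>0$,
\[
\lim_{g\to\infty}\prob^g_{\mathrm{WP}}\left((c_{\mathrm{WP}}-\eps)g<\Lm(X)\le\Ls(X)<(c_{\mathrm{WP}}+\eps)g\right)=1.
\]
Moreover, for every $p>0$,
\[
\lim_{g\to\infty}\frac{\E^g_{\mathrm{WP}}\left[(\Lm)^p\right]}{g^p}=c_{\mathrm{WP}}^{\,p}.
\]
\end{theorem}

\noindent The proof does not give the numerical value of $c_{\mathrm{WP}}$. For a single geodesic, the best upper bound we know of in the literature has order $g(\log g)^2$ and follows from work of Dozier and Sapir \cite{DS}.

In the Brooks--Makover model \cite{BM}, the sides of $2N$ oriented ideal triangles are paired uniformly at random and glued without shear. This gives a cusped surface $S_O$. Filling in its cusps and uniformizing gives, with probability tending to $1$, a closed connected hyperbolic surface $S_C$.

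\begin{theorem}\label{t:BM}
There is a constant $c_{\mathrm{BM}}\in[4\arccosh\sqrt2,\,6]$ such that for every $\eps>0$,
\[
\lim_{N\to\infty}\prob^N_{\mathrm{BM}}\left((c_{\mathrm{BM}}-\eps)N<\Lm(S_C)\le\Ls(S_C)<(c_{\mathrm{BM}}+\eps)N\right)=1.
\]
\end{theorem}

\subsection{Locality of the filling length}
To compare surfaces of different genera we must carry a filling system from one to the other. The difficulty is that being closed and being filling are global conditions.

Write $|X|$ for the area of $X$. We call a sequence of closed hyperbolic surfaces \emph{regular} if the systoles and first eigenvalues $\lambda_1$ are bounded away from $0$ and, for every $\rho$, the proportion of the area with injectivity radius less than $\rho$ tends to $0$. One sequence \emph{imitates} another if it can reproduce the local statistics of all finite sets of unit tangent vectors on the other (Definition \ref{d:imitate}).

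\begin{theorem}\label{t:local}
Let $(X_j)$ and $(X'_j)$ be regular sequences. If $(X'_j)$ imitates $(X_j)$, then
\[
\limsup_{j\to\infty}\left(\frac{\Ls(X'_j)}{|X'_j|}-\frac{\Lm(X_j)}{|X_j|}\right)\le0.
\]
In particular, $\Ls(X_j)/\Lm(X_j)\to1$ along every regular sequence.
\end{theorem}

\noindent For the proof we cut a shortest filling system into long segments, reproduce the segments on $X_j'$, and join them by mixing of the geodesic flow. Effective mixing was applied to filling geodesics in \cite{DS}.

It remains to show that random surfaces of different large genera imitate each other. We puncture a Weil--Petersson surface at a sparse Poisson set and take Penner's Delaunay triangulation \cite{P1,P2}. An exact entropy computation shows that its dual graph behaves, at the exponential scale, like a uniform random cubic graph with prescribed vertex types. Poisson sets of vanishing intensity were used on surfaces by Budzinski, Curien and Petri \cite{BCP}, and the limiting tessellations are studied in \cite{DCELU}. Budd and Curien \cite{BuC} use a related encoding for random punctured spheres.

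The last ingredient is Proposition \ref{p:graph}, which says that every local optimization problem on these random graphs has a limiting value. Convergence of this kind was conjectured for random regular graphs in \cite{HLS}. The interpolation method \cite{BGT,Sa} proves it under a convexity hypothesis that is not available for our problem. Proposition \ref{p:graph} is only a tool here and we claim no priority for it. Having no published reference, we prove it in full.

\subsection*{Plan of the paper}
Section \ref{s:pre} collects definitions and known results. Section \ref{s:fill} proves Theorem \ref{t:local}. Section \ref{s:graph} concerns random graphs and uses no geometry. Section \ref{s:random} combines the two to prove Theorems \ref{t:WP} and \ref{t:BM}.

\section{Preliminaries}\label{s:pre}

We write $H$ for Shannon entropy, $h$ for differential entropy and $I$ for mutual information. The symbol $o_\delta(1)$ denotes a quantity that tends to $0$ with $\delta$.

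\subsection{Patterns and the geodesic flow}
Identify $T^1\HH$, with its Sasaki metric, with $\mathrm{PSL}_2(\R)$. This group acts on the right on $T^1X$, and the geodesic flow is $v\mapsto va_t$.

\begin{definition}\label{d:imitate}
A \emph{pattern} on a hyperbolic surface $X$ of finite area is a pair $(P,B)$ of finite subsets of $T^1X$. Its \emph{local law} is the law of the pair
\[
\bigl(\{f\in\mathrm{PSL}_2(\R): vf\in P\},\ \{f\in\mathrm{PSL}_2(\R):vf\in B\}\bigr)
\]
for a uniformly random $v\in T^1X$. Closed sets carry the Chabauty topology, so local laws lie in a compact metric space. A sequence $(X'_j)$ \emph{imitates} $(X_j)$ if for any patterns on the $X_j$ there are patterns on the $X'_j$ such that the distance between the local laws tends to $0$.
\end{definition}

We use Ratner's mixing estimate in the form of \cite[Theorem 2]{Mat}. If $X$ is closed and $\lambda_1(X)\ge b>0$, then for smooth $f,f'$ on $T^1X$ and $t\ge1$,
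\begin{equation}\label{e:mix}
\left|\int f(v)f'(va_t)\,dv-\frac{\int f\int f'}{2\pi|X|}\right|\le Ce^{-\kappa t}\|f\|_{H^3}\|f'\|_{H^3},
\end{equation}
where $C,\kappa>0$ depend only on $b$.

We also use the Anosov closing lemma. Take a cyclic chain of orbit segments of length at least $1$, with gaps at most $\eta\le1/C$. Then some closed geodesic follows the chain within $C\eta$ in $T^1X$, and its length exceeds that of the chain by at most $C\eta$ per gap. Here $C$ is universal, since the shadowing takes place in $T^1\HH$.

\subsection{Random cubic graphs with types}
A \emph{scheme} consists of a finite set $\mathsf S$ of port types with an involution $s\mapsto\bar s$, a finite set $\mathsf A$ of vertex types with maps $s_1,s_2,s_3:\mathsf A\to\mathsf S$, and a probability vector $p$ on $\mathsf A$. We require that $q(s)=\frac13\sum_ip(s_i=s)$ satisfy $q(s)=q(\bar s)$.

Given vertices of types $a_1,\dots,a_n$, the \emph{port} $(v,i)$ has type $s_i(a_v)$. A \emph{matching} $G$ is a perfect matching $u\mapsto\bar u$ of the ports that pairs conjugate types. We view it as a cubic graph. A \emph{model} is a sequence of type assignments with $n\to\infty$, whose frequencies tend to $p$ and whose sets $\sG_n$ of matchings are nonempty. We give $\sG_n$ the uniform measure.

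Labelled graphs \emph{converge locally} if the empirical law of their rooted $r$-balls converges for every $r$. For a sequence of sets of graphs we require this for every choice of members. The \emph{Markov tree} of a scheme has a root of law $p$. Across each port of type $s$ one attaches, independently, a vertex and port $(a,i)$ with probability proportional to $p(a)\mathbf 1\{s_i(a)=\bar s\}$.

\begin{lemma}\label{l:std}
\begin{enumerate}
\item Suppose that $m$ ports are divided into boundedly many classes, each within one type. The \emph{table} of a matching is the joint law $\pi$ of the classes of $u$ and $\bar u$, for a uniform port $u$. Let $I(\pi)$ be their mutual information given the type of $u$. Each table that occurs has probability $\exp(-\frac m2I(\pi)+O(\log m))$.
\item If $f:\sG_n\to\R$ changes by at most $L$ when two edges are switched, then $\prob(|f-\E f|\ge\delta n)\le2\exp(-\delta^2n/(3L^2))$.
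\item A uniform matching converges locally in probability to the Markov tree. If $p>0$, the probability that $\delta n$ vertices lie on cycles of length at most $r$ is at most $\exp(-c_{\delta,r}\,n\log n)$ for large $n$.
\item There is a model on $n+o(n)$ vertices, $n=1,2,\dots$, that uses only types with $p>0$. If the type counts of two assignments differ by $o(n)$, their uniform matchings can be coupled to agree outside $o(n)$ ports.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Stirling's formula, and (2) is Azuma's inequality for the exposure of edges. The first claim of (3) follows by exploring from two independent roots. The event in the second claim forces $j=\lfloor cn\rfloor$ disjoint short cycles, and for small $c$ the expected number of such families is at most $C^j/j!$.

The first claim of (4) follows by rational approximation of $p$. For the second, restrict both matchings to a common set of $n-o(n)$ typed vertices. Delete random edges until both have the same number of edges of each type. Both are then uniform partial matchings with the same counts.
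\end{proof}

\subsection{Decorated surfaces}\label{ss:penner}
We follow \cite{P1,P2}. Horoballs of $\HH$ correspond equivariantly to nonzero vectors $w\in\R^2/\pm1$. Here $\log|w|^2$ is the signed distance from the base point to the horoball, and $2\arg w$ is the direction of its centre. The $\lambda$-length between two horoballs is $|\det(w,w')|$.

Let $Y$ have genus $g$ and $k$ cusps, decorated by horocycles of lengths $r_1,\dots,r_k$. An ideal triangulation of $Y$ has $n=4g-4+2k$ triangles. The numbers $\ell_e=\log\lambda_e$ on its edges are coordinates for the decorated surface. In a triangle with $\lambda$-lengths $a,b,c$, the horocyclic arc opposite to $a$ has length $a/(bc)$.

For almost every decorated surface, the triples of lifted horoballs lying on an ellipse centred at $0$ with no horoball in its interior form a triangulation, the \emph{Delaunay triangulation}. If such an ellipse has area $\pi x$, mapping it to a circle shows that the sides of the triangle are
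\begin{equation}\label{e:sine}
\lambda_i=x\sin\theta_i,\qquad\theta_1+\theta_2+\theta_3=\pi.
\end{equation}
In particular they satisfy the triangle inequalities.

Put $\eta(a,b,c)=da\wedge db+db\wedge dc+dc\wedge da$. The Weil--Petersson form, normalized as $\sum d\ell\wedge d\tau$ in Fenchel--Nielsen coordinates, is $-2\sum\eta(\ell_1,\ell_2,\ell_3)$, summed over the triangles. Its volume form satisfies
\begin{equation}\label{e:penner}
d\mathrm{Vol}_{\mathrm{WP}}\prod_id\log r_i=2^{4g+O(k)}\prod_ed\ell_e.
\end{equation}
For $k=1$ this is \cite[Theorem 6.1.2]{P2}, with constant $2^{4g-2}$. In general the two sides are proportional, because the two-form has constant coefficients and its kernel is spanned by the rescalings of the horocycles. The constant does not depend on the triangulation, since flips preserve $\prod d\ell_e$. Finally, add a puncture in a triangle with labels $a,b,c$, and let $x,y,z$ label the opposite new edges. This adds $2\eta(x+a,y+b,z+c)$ to the two-form, and so multiplies the constant by a universal factor.

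\section{From geodesic segments to filling closed geodesics}\label{s:fill}

In this section $C$ depends only on the lower bounds for the systole and $\lambda_1$. By \eqref{e:GWW} we have $\Lm(X)\le C|X|$. A set whose $1$-neighbourhood has area $a$ contains a $\frac12$-dense subset of at most $Ca$ points.

\begin{definition}
A pattern $(P,B)$ is a \emph{$(T,L,\theta,M)$-barrier} if the following hold.
\begin{enumerate}
\item Every geodesic segment of length $L$ either passes within distance $1$ of a footpoint of $B$, or crosses one of the segments $va_{[0,T]}$, $v\in P$, at an angle at least $\theta$ and at distance at least $1$ from the ends of that segment.
\item Every open unit ball of $T^1\HH$ contains at most $M$ lifts of points of $P$, and at most $M$ lifts of points of $Pa_T$.
\end{enumerate}
\end{definition}

Joining the segments will cost about $\log(MT/\theta)$ per segment, so this quantity must be small compared with $T$.

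\begin{proposition}\label{p:barrier}
Let $(X_j)$ be regular and $\eps>0$. After passing to a subsequence, there are $T,L,M\ge1$ and $\theta,\delta\in(0,1)$ with $\log(2MT/\theta)\le\eps T$ such that each $X_j$ has a $(T,L,\theta,M)$-barrier with $P$ and $B$ both $\delta$-separated and
\[
T\cdot\#P\le\Lm(X_j),\qquad\#B\le\eps|X_j|.
\]
\end{proposition}

\begin{proof}
Fix a large integer $D$. Let $X=X_j$ with $j$ large, and let $\gamma$ be a shortest filling closed multi-geodesic on $X$.

\emph{Step 1: long chords.} Let $K\subset\HH$ be a lift of a closed complementary polygon of $\gamma$ with perimeter at least $1$. It is convex, so its $1$-neighbourhood $K^+$ has area at most $C\ell(\partial K)$. Fix $o\in K$. By averaging, there is $r$ such that the part of $K^+$ where $d(o,\cdot)\in r+D\mathbb Z+[-1,1]$ has area at most $C\ell(\partial K)/D$. Choose a maximal $\frac12$-separated subset of $\{x\in K:d(o,x)\in r+D\mathbb Z\}$. Doing this for all such polygons gives a set $B_1\subset X$ with $\#B_1\le C|X|/D$.

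Along a geodesic segment of length $3D$, the function $d(o,\cdot)$ varies by at least $\frac32D-\log2>D$. Hence every such segment either crosses $\gamma$ transversally or passes within $\frac12$ of $B_1$.

\emph{Step 2: crowded regions.} Let $\widetilde\gamma$ be the full preimage of $\gamma$, and put
\[
\varphi(x)=\log\Bigl(1+\int_{\widetilde\gamma}e^{-2d(x,y)}\,dy\Bigr).
\]
This is a $2$-Lipschitz function on $X$, and $\int_Xe^\varphi\le C|X|$ by unfolding. Let $N(t)$ count the points of the parametrized curve $\gamma$ at which $\varphi=t$. Then $\int N(t)\,dt\le2\ell(\gamma)$. So some $t\in[D,De^{D^2}]$ has $tN(t)\le C|X|/D^2$. Put $T=D\lceil t\rceil$. Along a subsequence, $T$ does not depend on $j$.

The part of $\gamma$ where $\varphi<t$ consists of at most $N(t)$ arcs and some whole components. Cut each of these into segments of length $T$ and one shorter remainder. Let $P$ be the set of initial vectors of the segments. Each segment carries its own unit arc of $\gamma$ at either end, and $\varphi\le t$ there. Hence condition (2) holds with $M=Ce^{\lceil t\rceil}$.

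The remainders of the arcs have total length at most $TN(t)\le C|X|/D$. The same bound holds for the remainders of components longer than $DT$, and for the number of all these remainders. The other components lie where the injectivity radius is at most $DT$, and the $1$-neighbourhood of that set has area $o(|X|)$. The $1$-neighbourhood of $\{\varphi\ge t\}$ has area at most $Ce^{-t}|X|$. So there is a set $B_2$ with $\#B_2\le C|X|/D$ that is $\frac12$-dense in the part of $\gamma$ not covered by the segments.

\emph{Step 3: small angles.} On each segment mark points spaced $D$ apart, and also the points at distance $0$, $1$ and $2$ from the ends. This gives a set $B_3$ with $\#B_3\le C|X|/D$. Let $B$ consist of one vector over each point of $B_1\cup B_2\cup B_3$. Put $L=7D$ and $\theta=e^{-2D}$.

Suppose that a segment of length $L$ stays more than $\frac12$ away from the footpoints of $B$. By Step 1 its middle part of length $3D$ crosses $\gamma$. By the choice of $B_2$ and $B_3$, the crossing lies on one of our segments, at distance at least $2$ from its ends. The angle is at least $2\theta$, for otherwise the crossing segment would pass within $\frac12$ of the nearest marked point.

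Thus condition (1) holds with room to spare. It survives when $P$ and $B$ are replaced by maximal $\delta$-separated subsets, for $\delta=\delta(T,\theta)$ small. Finally $\log(2MT/\theta)\le Ct\le CT/D$, so it suffices to take $D$ large.
\end{proof}

\begin{lemma}\label{l:join}
Consider $m$ oriented geodesic segments of length at least $1$ on $X$. Suppose that every unit ball of $T^1\HH$ contains at most $M$ lifts of their initial vectors and at most $M$ lifts of their terminal vectors. For $0<\theta<1$ there is one closed geodesic that follows each segment within $\theta$ in $T^1X$, and whose length exceeds their total length by at most
\[
Cm\log\frac{CM|X|}{m\theta}.
\]
\end{lemma}

\begin{proof}
Regard each segment as a chain. Suppose that $k\ge2$ chains remain, and choose two disjoint groups of $k'=\lfloor k/2\rfloor$ chains. Put $\eta=\theta/C$. Let $f$ be a sum of nonnegative bumps of integral $1$ and radius $\eta$ at the terminal vectors of the first group. Define $f'$ in the same way at the initial vectors of the second group. Their squared Sobolev norms are at most $Ck'M\eta^{-9}$.

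By \eqref{e:mix}, $\int f(v)f'(va_t)\,dv>0$ for $t=C\log(CM|X|/(k\theta))$. So an orbit segment of this length joins two different chains, with gaps at most $\eta$. Repeat until one chain is left, and join its two ends in the same way. Summing over $k\le m$ and applying the closing lemma gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Pass to a subsequence realizing the upper limit, and fix a small $\eps$. Take the barriers $(P_j,B_j)$ of Proposition \ref{p:barrier}, with $\delta$ smaller than all the systoles. We may assume that their local laws converge to a law $\Lambda$.

Choose patterns $(P'_j,B'_j)$ on $X'_j$ whose local laws converge to $\Lambda$. Replace both sets by maximal $\delta/2$-separated subsets. This does not change the limit, because $\Lambda$ is carried by $\delta$-separated sets. On separated sets, summing a continuous function of compact support is a bounded continuous operation. Hence $\#P'_j/|X'_j|$ and $\#B'_j/|X'_j|$ have the same limits as the corresponding ratios on $X_j$.

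The barrier conditions are closed, so they hold $\Lambda$-almost surely. By compactness, slightly weaker conditions hold on any fixed ball for all nearby separated patterns. They therefore hold on a ball of any fixed radius around all but $o(|X'_j|)$ of the volume of $T^1X'_j$. After deleting $o(|X'_j|)$ points from $P'_j$ and adding $o(|X'_j|)$ points to $B'_j$, we obtain the following.
\begin{itemize}
\item Every complete geodesic passes within $2$ of a footpoint of $B'_j$, or crosses a segment $va_{[0,T]}$, $v\in P'_j$, at an angle at least $\theta/2$ and at distance at least $\frac12$ from its ends.
\item Condition (2) holds with $CM$ in place of $M$.
\end{itemize}

Take a maximal $1$-separated subset of the footpoints of $B'_j$. Around a lift of each, place a fixed regular polygon containing the disk of radius $4$. Prolong its sides by $1$ at both ends and project them to $X'_j$. This gives at most $C\eps|X'_j|$ auxiliary segments of bounded length, which satisfy the hypothesis of Lemma \ref{l:join} with $M=C$. A geodesic passing within $2$ of a footpoint of $B'_j$ crosses one of them away from its ends, at an angle bounded below by a universal constant.

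Apply Lemma \ref{l:join} to the segments of $P'_j$ with accuracy $\theta/C$. Since $\#P'_j\le C|X'_j|/T$, the excess length is at most $C|X'_j|\log(2MT/\theta)/T\le C\eps|X'_j|$. Apply it to the auxiliary segments with accuracy $1/C$. This gives a closed geodesic of length at most $C\eps\log(1/\eps)|X'_j|$. Cut both closed geodesics open inside a connecting segment and apply the lemma once more, with $m=2$ and accuracy $\theta/C$. This costs $O(\log|X'_j|)$. We obtain a closed geodesic $\gamma'$ with
\[
\frac{\ell(\gamma')}{|X'_j|}\le\frac{\Lm(X_j)}{|X_j|}+C\eps\log\frac1\eps+o(1).
\]
Every complete geodesic crosses $\gamma'$ transversally. A complementary region other than a disk would contain an essential closed curve, and the geodesic representative of that curve would not cross $\gamma'$. Hence $\gamma'$ fills. Letting $\eps\to0$ proves the inequality. The last assertion follows because every sequence imitates itself and $\Lm(X)\ge|X|/4$.
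\end{proof}

\begin{proposition}\label{p:16}
Every regular sequence satisfies $\limsup\Lm(X_j)/|X_j|\le4/\pi$.
\end{proposition}

\begin{proof}
By \cite[Sections 2.1 and 3]{GWWu}, $\Lm(X)$ is at most twice the length of any geodesic graph that cuts $X$ into disks. By Isokawa's formula, the Poisson--Voronoi tessellation of $\HH$ of intensity $\beta$ has edge length $2/\pi+o_\beta(1)$ per unit area; see \cite[Section 2.3]{BCP}.

Take a Poisson set of intensity $\beta$ on $X_j$. Keep the boundaries of the cells that have diameter at most $\rho$ and whose nuclei have injectivity radius at least $5\rho$. Their expected length is at most $(2/\pi+o_\beta(1))|X_j|$. As $j\to\infty$ and then $\rho\to\infty$, the expected proportion of the area within distance $2$ of the other cells tends to $0$.

Fix a geodesic triangulation of $X_j$ by embedded triangles of diameter at most $1$, with at most $C$ of them meeting any unit disk. Add the sides of the triangles that meet the other cells. Every complementary region of the resulting graph lies in an embedded disk, so a subgraph cuts $X_j$ into disks. Now let $\beta\to0$.
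\end{proof}

\section{Local optimization on random cubic graphs}\label{s:graph}

An \emph{objective} for a scheme consists of a finite set $\Sigma$ of spins, a radius $r_0$, and a Lipschitz function $\Phi$ on the probability vectors on rooted $r_0$-balls labelled by types, port numbers and spins. For an assignment $\sigma$ of spins to the vertices of $G$, let $\Phi(G,\sigma)$ be the value of $\Phi$ at the empirical law. Put $\Phi^*(G)=\max_\sigma\Phi(G,\sigma)$. Lemma \ref{l:std}(2) applies to $n\Phi^*$.

\begin{proposition}\label{p:graph}
For every scheme and objective there is a number $\phi$ such that $\E\Phi^*\to\phi$ in every model.
\end{proposition}

By Lemma \ref{l:std}(4) we may assume that $p>0$ and $q>0$.

A \emph{refinement} consists of a finite set $\mathsf C$ of colours with an involution, an equivariant surjection $\mathsf C\to\mathsf S$, and a probability vector $\nu$ on
\[
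\widehat{\mathsf A}=\{(a,c_1,c_2,c_3):c_i\text{ lies over }s_i(a)\}.
\]
We require that $\nu$ have marginal $p$ and define a scheme with port types $\mathsf C$. We again write $q(c)$ for its port frequencies. The refinement is \emph{positive} if $\nu>0$ on $\widehat{\mathsf A}$.

A \emph{colouring} of $G$ gives each port $u$ a colour $c_u$ over its type, with $c_{\bar u}=\bar c_u$. By Lemma \ref{l:std}(1), the number of coloured matchings with prescribed feasible frequencies $\nu+o(1)$ is
\begin{equation}\label{e:F}
|\sG_n|\,e^{nF(\nu)+o(n)},\qquad F(\nu)=H(c_1,c_2,c_3\mid a)-\tfrac32H(c\mid s).
\end{equation}
This is the entropy functional of Bowen \cite{Bo} and of Bordenave and Caputo \cite{BC}; see also \cite{BBS}.

\begin{definition}
A refinement has \emph{cost at most $R$} if, in some model, there are sets $\mathcal E_n\subset\sG_n$ with $|\mathcal E_n|\ge e^{-Rn-o(n)}|\sG_n|$ whose members can be coloured so as to converge locally to the Markov tree of $\nu$.
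\end{definition}

We first show that a value attained along some sequence of sizes is nearly attained by a positive refinement of small cost. We then show that small cost along one sequence of sizes implies an entropy bound at all sizes.

\subsection{Passing to a Markov tree}
The rewiring below is a local version of Marton's coupling \cite{Mar}.

\begin{lemma}\label{l:markov}
Suppose that $\E\Phi^*\to\phi$ in some model, and let $\eps>0$. There are a positive refinement $\nu$ of cost at most $\eps$ and a map $\widehat{\mathsf A}\to\Sigma$ such that the resulting spins on the Markov tree of $\nu$ have $\Phi\ge\phi-\eps$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the colours.} Consider the law
\[
\mathsf P(G,\sigma)=\frac1{|\sG_n|}\cdot\frac{e^{\beta n\Phi(G,\sigma)}}{\sum_{\sigma'}e^{\beta n\Phi(G,\sigma')}}.
\]
For a large fixed $\beta$, we have $\Phi\ge\phi-\eps/2$ with probability tending to $1$. By compactness, along a subsequence there are sets $\mathcal X_n$ of pairs with $\mathsf P(\mathcal X_n)\ge1/n$ that converge locally to a law $\mu$ on labelled trees with $\Phi(\mu)\ge\phi-\eps/2$. Note that $|\mathcal X_n|\ge|\sG_n|/n$.

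Define the \emph{view} $t_r(u)$ of a port $u=(v,i)$ recursively. Let $t_0(u)$ be its type. Let $t_r(u)$ consist of $a_v$, $\sigma_v$, $i$ and the views $t_{r-1}$ of the partners of the other two ports of $v$. Colour $u$ by $(t_r(u),t_r(\bar u))$, and let $\nu_r$ be the resulting frequencies under $\mu$. We decode the spin of a vertex from the colour of its first port.

Suppose that a coloured matching has exactly the same frequencies as one obtained in this way. By induction on the depth, its colours are then the views of its decoded spins. So by \eqref{e:F}, the number of pairs $(G,\sigma)$ sharing the depth-$r$ frequencies of a given member of $\mathcal X_n$ is $|\sG_n|e^{nF(\nu_r)+o(n)}$. It follows that $F(\nu_r)$ decreases to a limit $F_\infty$. There are only polynomially many frequency vectors, so $F_\infty\ge0$. Let $r\to\infty$ slowly and discard the graphs with many short cycles, using Lemma \ref{l:std}(3). We obtain sets $\mathcal X'_n$ that converge locally to $\mu$ and have size at least $|\sG_n|e^{nF_\infty-o(n)}$.

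Fix a small $\eta>0$, and then $r$ with $F(\nu_r)<F_\infty+\eta$. Independently with probability $\zeta$, recolour each edge by a uniform colour over its type. The members of $\mathcal X_n$ and of $\mathcal X'_n$ then converge locally in probability to a law $\mu'$ whose vertex marginal $\nu$ is a positive refinement. We keep only the outcomes with at most $2\zeta n$ recoloured edges.

Take $\zeta$ small in terms of $r$ and $\eta$. Then $F(\nu)<F(\nu_r)+\eta$, and each outcome comes from at most $e^{\eta n}$ pairs. Comparing $|\mathcal X'_n|$ with \eqref{e:F}, we find assignments of colours to the ports with the following property.
\begin{enumerate}
\item[$(*)$] A proportion at least $e^{-4\eta n}$ of the colour-respecting matchings converges locally to $\mu'$.
\end{enumerate}

\emph{Step 2: rewiring.} Fix integers $K,M$, and consider a coloured matching. Give each edge an independent uniform \emph{batch} in $\{1,\dots,M\}$, recorded on both of its ports. We treat the batches in increasing order.

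The \emph{class} of a port of batch $j$ is its $K$-neighbourhood in the graph formed by the batches already treated, with all types, colours and batch labels. Let $\pi_j$ be the table of batch $j$ for these classes. Let $\pi_j^*$ be the table of an independent uniform colour-respecting matching of the same ports. For each pair of classes, keep a uniformly chosen set of edges whose size is the smaller of the two counts. Rematch the other ports uniformly, subject to obtaining the table $\pi^*_j$. This procedure has three properties.

(a) \emph{It preserves the uniform law on colour-respecting matchings.} Given the batch labels, the batches of a uniform matching are independent and uniform. Step $j$ commutes with the class-preserving permutations of the ports, and these act transitively on the matchings with a given table. So its output is uniform given the earlier batches.

(b) \emph{The law of balls of radius $K/2$ in the output is within $O_K(1/M)+o(1)$ of that of the Markov tree.} In $\pi^*_j$ the two classes are asymptotically independent given the colour. Consider a labelled tree of radius at most $K/2$ whose edges lie in distinct batches. Remove the edge of the latest batch. The two halves can be read from the classes of its ports. By induction, the frequency of the tree in the output is asymptotically its frequency in the Markov tree with independent batches. Such trees carry mass $1-O_K(1/M)$.

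(c) \emph{If the input converges locally to $\mu'$, then with high probability at most $2\sqrt\eta\,n$ edges change.} By induction on $j$, the graph carrying both the old and the new edges converges locally in probability to a random tree that depends only on $\mu',K,M$. Indeed, a step first marks uniform subsets, of convergent densities, in locally defined classes. Locally this is independent marking. It then adds uniform matchings between marked classes. An exploration crossing a new edge arrives at an almost uniform port of a prescribed class, far from everything seen before.

In particular $\pi_j$ has a limit depending only on $\mu',K,M$. Let $I_j$ be its mutual information given the colour. For a uniform input, apply Lemma \ref{l:std}(1) to each batch, given the earlier ones. The tables approach these limits with probability at most $\exp(-\frac{3n}{2M}\sum_jI_j+o(n))$. By $(*)$, $\frac1M\sum_jI_j\le3\eta$. The proportion of batch $j$ that is rematched is the total variation distance between $\pi_j$ and $\pi_j^*$. By Pinsker's inequality it is at most $\sqrt{I_j/2}+o(1)$. This proves (c).

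\emph{Step 3: counting the outputs.} Let $K,M\to\infty$ slowly, with $M$ so much larger than $K$ that the error in (b) tends to $0$. Sample $(G,\sigma)$ from $\mathsf P$, colour it, recolour it and rewire it. Call the output $(G',c)$, and let $\sigma'$ be its decoded spins. With probability at least $1/(2n)$ the run is \emph{successful}: $(G,\sigma)\in\mathcal X_n$, at most $2\zeta n$ edges are recoloured, and the conclusions of (b) and (c) hold.

Changing one spin or switching two edges changes $\log\mathsf P$ by a bounded amount. So in a successful run
\[
\mathsf P(G,\sigma)\le e^{C\sqrt\eta\,n}\,\mathsf P(G',\sigma'),
\]
where $C$ depends only on $\beta$ and $\Phi$. Given $c$, there are at most $e^{\eta n}$ choices of $\sigma$. By (a), the probabilities of rewiring $G$ to $G'$ sum to $1$ over $G$. Given $(G',\sigma')$, the colouring $c$ is given by the views of $(G',\sigma')$, except within distance $r+1$ of the recoloured ports. So there are at most $e^{\eta n}$ choices of $c$, if $\zeta$ is small.

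Summing over $\sigma'$, a given $G'$ is the output of a successful run with probability at most $e^{(C+2)\sqrt\eta\,n}/|\sG_n|$. Hence $\nu$ has cost at most $(C+2)\sqrt\eta$. A successful run changes $\Phi$ by $O(\sqrt\eta)$, so it suffices to take $\eta$ small.
\end{proof}

\subsection{Stable fixed points}
Let $\nu$ be a positive refinement. A \emph{message} at a port is a probability vector on the colours over its type. We view it in $\R^D$, where $D=|\mathsf C|$. The \emph{children} of a port $u=(v,i)$ are the partners of the other two ports of $v$. Given messages $x_u$, put $y_u=x_{\bar u}$ and
\[
Y_v=(y_{(v,j)})_{j=1,2,3},\qquad W_u=\bigl(a_v,i,(y_{(v,j)})_{j\ne i}\bigr).
\]
Bayes' rule at a vertex is the belief propagation map
\[
\Psi\bigl(a,i,(y_j)_{j\neq i}\bigr)(c)\ \propto\sum_{(c_1,c_2,c_3):\,c_i=c}\nu(a,c_1,c_2,c_3)\prod_{j\ne i}\frac{y_j(\bar c_j)}{q(c_j)}.
\]
Since $\nu>0$, its values give every admissible colour a probability bounded below.

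A \emph{fixed point} is a law $\Pi$ of a pair $(c,x)$, with $c\sim q$ and $\prob(c=\cdot\mid x)=x$, that is reproduced by the following operation. Draw a vertex from $\nu$ and a uniform port $i$. For $j\ne i$, draw $y_j$ independently from $\Pi$ conditioned on the colour $\bar c_j$. Output $(c_i,\Psi(a,i,(y_j)))$.

By Kolmogorov's extension theorem, a fixed point defines messages on the Markov tree with $x_u=\Psi(W_u)$ at every port. Given the colours of a finite subtree, the outside branches with their inward messages are independent. Let $\sF_u$ be generated by the vertex types, port numbers and messages at $u$ and its descendants. Bayes' rule gives $\prob(c_u=\cdot\mid\sF_u)=x_u$.

Below, $v$ is the root, $u$ is a uniform port of $v$, and $s$ is the type of $u$. We call $\Pi$ \emph{stable} if
\[
\chi_k:=\sum_{u'}I(c_u;c_{u'}\mid\sF_u)\longrightarrow0,
\]
where $u'$ runs over the descendants of $u$ in generation $k$. Writing $c_v$ for the three colours at $v$, put
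\[
\mathsf B(\Pi)=H(c_v\mid a_v,Y_v)-\tfrac32H(c_u\mid x_u,y_u)-F(\nu).
\]
Let $V$ be the mean relative entropy of the law of $Y_v$ given $a_v$, with respect to the product of the laws of $y_u$ given $s=s_i(a_v)$, $i=1,2,3$. Let $U=I(x_u;y_u\mid s)$. Conditional independence gives
\[
I(c_v;Y_v\mid a_v)=3I(c_u;x_u\mid s)-V,\qquad I(c_u;x_u,y_u\mid s)=2I(c_u;x_u\mid s)-U.
\]
Therefore
\begin{equation}\label{e:B}
\mathsf B(\Pi)=V-\tfrac32U.
\end{equation}

\begin{lemma}\label{l:first}
If $\nu$ is positive and has cost at most $R$, then $\mathsf B(\Pi)\le R$ for every stable fixed point $\Pi$.
\end{lemma}

\begin{proof}
\emph{Step 1: the messages are functions of the colours.} Replace the message $x_{u'}$ at a descendant of $u$ by $x'$, and recompute along the path to $u$. Put $\varrho=x'(c_{u'})/x_{u'}(c_{u'})$. Then $x_u(c)$ changes by
\[
\mathrm{Cov}(\mathbf 1\{c_u=c\},\varrho\mid\sF_u)\big/\E(\varrho\mid\sF_u).
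\]
Since $\varrho$ is bounded above and below, Pinsker's inequality bounds the mean square of this change by $C\,I(c_u;c_{u'}\mid\sF_u)$. The same bound holds for the derivative of $x_u$ in $x_{u'}$.

By the Efron--Stein inequality, the variance of $x_u$ given the coloured tree down to generation $k$ has mean at most $C\chi_k$. So $x_u$ is a measurable function of the coloured tree. (This property is called endogeny in \cite{AB}.) Approximating by functions of finite balls, we can put messages on each coloured $G\in\mathcal E_n$ so that these graphs converge locally to the tree with its messages.

\emph{Step 2: a Gaussian perturbation.} Extend $\Psi$ from a neighbourhood of the set of messages to all real vectors, with bounded first and second derivatives. Let $J$ be the block matrix of the derivatives $\partial\Psi(W_u)/\partial x_{u'}$, where $u'$ is a child of $u$. It has bounded norm. Fix $k$ and $\eta,\eps>0$, and let $Q(z)=1+z+\dots+z^{k-1}$. On the graphs and on the tree put
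\[
\tilde x=x+\eps\,(Q(J)Z+\eta Z'),
\]
where $Z,Z'$ have independent standard Gaussian coordinates. Define $\tilde y,\tilde Y,\tilde W$ from $\tilde x$.

On the tree, Taylor's formula and $(1-J)Q(J)=1-J^k$ show that the residual $\xi_u=\tilde x_u-\Psi(\tilde W_u)$ satisfies
\begin{equation}\label{e:res}
\E|\xi_u|^2\le D\eps^2\bigl(1+C\sqrt{\chi_k}+C\eta+C_k\eps\bigr)^2.
\end{equation}

Let $G$ be uniform in $\mathcal E_n$. We claim that
\begin{equation}\label{e:det}
\liminf\frac1n\,h(\tilde x\mid G)\ge\frac{3D}2\log(2\pi e\eps^2).
\end{equation}
Take any sequence $G\in\mathcal E_n$, and a limit $\tau$ of the eigenvalue distributions of $J$. For $j\ge1$ we have $\operatorname{tr}J^j=o(n)$, since there are few short cycles. By Step 1, $\|J^j\|^2_{\mathrm{HS}}\le(C\chi_j+o(1))n$. By Schur's inequality, $\int|z|^{2j}d\tau$ is bounded in $j$. So $\tau$ lives on the closed unit disk, and $\int z^jd\tau=0$ for $j\ge1$.

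On the closed unit disk consider the functions
\[
f_n(w)=\frac1{6nD}\log\det\bigl(Q(wJ)Q(wJ)^*+\eta^2\bigr)\ge\frac1{3nD}\log|\det Q(wJ)|.
\]
The $f_n$ are uniformly Lipschitz. Average the inequality over $w$ in a small disk near $1$ whose closure lies in the open unit disk. The average of $\log|Q(wz)|$ is continuous in $z\in\mathbb C$, is harmonic near the closed unit disk, and vanishes at $0$. Its $\tau$-integral is therefore $0$. Hence $\liminf f_n(1)\ge0$, which gives \eqref{e:det}.

\emph{Step 3: an upper bound for the same entropy.} We have
\[
h(\tilde x\mid G)=h(\tilde y)-H(G)+H(G\mid\tilde y).
\]
The first term is at most $n\,h(\tilde Y_v\mid a_v)$ for a uniform vertex $v$. Also $H(G)\ge\log|\sG_n|-Rn-o(n)$. To bound the last term, sort the ports into classes by a finite partition of the values of $(\tilde W_u,\tilde y_u)$ with null boundaries, and apply Lemma \ref{l:std}(1).

Let $n\to\infty$ and then refine the partition. Differential entropy is upper semicontinuous under weak convergence with bounded fourth moments. So \eqref{e:det} gives, on the tree,
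\begin{equation}\label{e:ev}
\frac{3D}2\log(2\pi e\eps^2)\le h(\tilde Y_v\mid a_v)-\frac32I(\tilde W_u,\tilde y_u;\tilde W_{\bar u},\tilde y_{\bar u}\mid s)+R.
\end{equation}
Here $h(\tilde Y_v\mid a_v)=3h(\tilde y_u\mid s)-\tilde V$, where $\tilde V$ is defined like $V$. By the chain rule and the symmetry between $u$ and $\bar u$, the mutual information in \eqref{e:ev} is at least
\begin{multline*}
I(\tilde W_u;\tilde W_{\bar u}\mid s)+2I(\tilde y_u;\tilde W_{\bar u}\mid\tilde W_u)\\
\ge I(\tilde W_u;\tilde W_{\bar u}\mid s)+2\bigl(h(\tilde y_u\mid s)-I(\tilde y_u;\tilde W_u\mid s)-h(\xi_{\bar u})\bigr).
\end{multline*}
Bound $h(\xi_{\bar u})$ by the entropy of a Gaussian vector, using \eqref{e:res}. We obtain
\begin{multline*}
\tilde V-3I(\tilde y_u;\tilde W_u\mid s)+\tfrac32I(\tilde W_u;\tilde W_{\bar u}\mid s)\\
\le R+3D\log\bigl(1+C\sqrt{\chi_k}+C\eta+C_k\eps\bigr).
\end{multline*}

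Now $\tilde W_u$ and $\tilde y_u$ are functions of $\sF_u$ and $\sF_{\bar u}$ respectively, and of disjoint sets of Gaussian coordinates. These two $\sigma$-fields are independent given $c_u$, and $x_u$, $x_{\bar u}$ are sufficient statistics for $c_u$. By data processing, $I(\tilde y_u;\tilde W_u\mid s)\le U$. As $\eps\to0$, lower semicontinuity of relative entropy gives $\liminf\tilde V\ge V$ and $\liminf I(\tilde W_u;\tilde W_{\bar u}\mid s)\ge U$. Letting $\eta\to0$ and $k\to\infty$, we get $V-\frac32U\le R$. By \eqref{e:B} this is the claim.
\end{proof}

\subsection{The entropy of a planted colouring}
Take a uniform coloured matching $(G,c)$ with prescribed vertex types and with prescribed frequencies tending to $\nu$. Let $\mathsf s(\nu)$ be the upper limit of $H(c\mid G)/n$ over all such sequences.

\begin{lemma}\label{l:cavity}
If $\nu$ is positive and has cost at most $R$, then $\mathsf s(\nu)\le F(\nu)+R$.
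\end{lemma}

The proof follows the cavity scheme of \cite{ASS,CKPZ} and uses Montanari's pinning argument \cite{Mon}.

\begin{proof}
\emph{Step 1: partial configurations.} A \emph{partial configuration} has vertices with types in $\widehat{\mathsf A}$. Each port is \emph{matched} to a port of the conjugate colour, or is \emph{free}, or is \emph{revealed}. Its \emph{counts} are the numbers of vertices of each type, of edges of each colour, and of free ports of each colour. The \emph{observation} $\sO$ consists of the types in $\mathsf A$, the matching, the status of every port, and the colours of the revealed ports. All our random configurations are uniform given their counts.

If two of them have size $O(N)$ and counts within $\delta N$ of the same vector, then
\begin{equation}\label{e:cont}
\text{their entropies $H(c\mid\sO)$ differ by at most }o_\delta(1)N+o(N).
\end{equation}
To see this, consider three moves. One deletes a random vertex of a given type and reveals the ports matched to it. One cuts a random edge of a given colour and reveals its ports. One reveals a random free port of a given colour. By symmetry each move preserves uniformity given the counts, and $O(\delta N)$ moves bring both configurations to the same counts. Announcing the counts, the moves and the colours involved has entropy at most $o_\delta(1)N+o(N)$. Afterwards the remaining colours are uniform among those compatible with the reduced observation and counts. This proves \eqref{e:cont}.

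Fix a small $\gamma>0$, and let $\mathcal R$ be the rectangle $1-4\gamma\le t\le1-3\gamma$, $\gamma\le\kappa\le2\gamma$. For real $N$ and $(t,\kappa)$ near $\mathcal R$, take independent Poisson counts. Choose the means so that there are on average $N\nu(\hat a)$ vertices of type $\hat a$, and $3Ntq(c)$ matched and $3N\kappa q(c)$ free ports of colour $c$. We condition on feasibility, which fails with exponentially small probability. Put
\[
\mathsf H(N,t,\kappa)=H(c\mid\sO),\qquad\mathsf a=\E\sum_vH_\sO(c_v),\qquad\mathsf b=\E\sum_{\text{edges }e}H_\sO(c_e).
\]
The subscript $\sO$ means that the quantity is computed under the posterior law. By \eqref{e:cont}, $\mathsf H$ is within $o_\gamma(1)N+o(N)$ of the entropy $H(c\mid G)$ at size $N$.

\emph{Step 2: choice of parameters.} Cut and reveal each edge independently with probability $1-\lambda$. By Poisson thinning this replaces $t$ by $\lambda t$, up to an exponentially small error. Knowing which revealed ports arose in this way says nothing more about the other colours. Differentiating in $\lambda$ gives
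\[
\mathsf H(N,t,\kappa)-\mathsf H(N,\lambda t,\kappa)=\int_{\lambda t}^t\mathsf b(N,t',\kappa)\frac{dt'}{t'}+o(1).
\]
Alternatively, announce the colours of each vertex independently with probability $1-\lambda$, and delete it. Subadditivity of entropy and \eqref{e:cont} give
\[
\mathsf H(N,t,\kappa)\le(1-\lambda)\,\mathsf a(N,t,\kappa)+\mathsf H(\lambda N,\lambda t,\kappa)+o(N).
\]
Subtract, and let $\langle\cdot\rangle$ denote the average over $\mathcal R$ for the measure $dt\,d\kappa/t$. Then
\[
\langle\mathsf H(N,\lambda t,\kappa)\rangle-\langle\mathsf H(\lambda N,\lambda t,\kappa)\rangle\le(1-\lambda)\langle\mathsf a-\mathsf b\rangle+O_\gamma((1-\lambda)^2N)+o(N).
\]
Take $N$ along a sequence realizing the upper limit of $\langle\mathsf H(N,\lambda t,\kappa)\rangle/N$. The left side is then at least $(1-\lambda)(\mathsf s(\nu)-o_\gamma(1))N-o(N)$. Letting $\lambda\to1$ gives
\[
\limsup\langle\mathsf a-\mathsf b\rangle/N\ge\mathsf s(\nu)-o_\gamma(1).
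\]

Call the edges and free ports \emph{sites}, and now thin all sites at the same rate. The first derivative of the entropy in $\lambda$ is $O(N)$. The second is $\lambda^{-2}\,\E\sum_{i\ne j}I_\sO(c_i;c_j)$, summed over pairs of remaining sites. So the average of this sum over $\mathcal R$ is $O_\gamma(N)$. By Markov's inequality, there is a sequence $N\to\infty$ with convergent parameters $(t,\kappa)\in\mathcal R$ along which
\begin{equation}\label{e:good}
\mathsf a-\mathsf b\ge(\mathsf s(\nu)-o_\gamma(1))N,\qquad\E\sum_{i\ne j}I_\sO(c_i;c_j)\le C_\gamma N.
\end{equation}

\emph{Step 3: the limiting refinement.} In the Markov tree of $\nu$, declare each edge independently matched, free or revealed, with the limiting probabilities $t$, $\kappa$ and $1-t-\kappa$. Our configurations converge locally to the cluster of matched edges at the root.

Include the status and any revealed colour in the port type, and give the unmatched ports a dummy colour. We obtain the Markov tree of a positive refinement $\nu'$ of a new scheme, with $F(\nu')=F(\nu)+o_\gamma(1)$. Its cost is at most $R+o_\gamma(1)$. To see this, mark the coloured graphs of $\mathcal E_n$ in the same way, and keep the most frequent of the $e^{o_\gamma(1)n}$ resulting type assignments.

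\emph{Step 4: the fixed point.} By \eqref{e:good} and Pinsker's inequality, the posterior covariance matrix of the colour indicators of the sites has Hilbert--Schmidt norm $O(\sqrt N)$ in probability. So the squared covariances of any one event with these indicators have sum $O(\sqrt N)$. By induction, the colours of any fixed number of random free ports are asymptotically independent under the posterior law.

Let $\Pi_N$ be the empirical law of $(c_u,x_u)$ over the free ports, where $x_u=\prob(c_u=\cdot\mid\sO)$. Pass to a subsequence along which $\Pi_N$ converges in law to a random $\Pi$. By the asymptotic independence, almost every $\Pi$ satisfies $c\sim q$ and $\prob(c=\cdot\mid x)=x$.

Sample from the tree of Step 3, with its original colours, the matched cluster to a fixed depth around a root. The root may be a vertex, a matched edge or a free port. Add this finite tree to the configuration. Join each matched port leaving it to a uniform free port of the conjugate colour, and renumber the vertices at random. Given the tree and the counts, the result is uniform among the configurations with a marked copy of that tree. The number of copies is concentrated, and a bounded shift of the Poisson counts has total variation $o(1)$. So the result is within $o(1)$ in total variation of the original configuration with a uniform root. The two posterior laws are therefore also close in mean.

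Each colour has $(3\kappa q(c)+o(1))N$ free ports. So Bayes' rule and the asymptotic independence show that the posterior law on the added tree is, up to $o(1)$, computed by belief propagation from the messages at the attachment ports. They also show that the messages at most other free ports change by $o(1)$, so that $\Pi_N$ is asymptotically unchanged. Given $\Pi_N$ and the colours of the tree, the incoming messages are asymptotically independent samples from $\Pi_N$ conditioned on the colours.

We apply this to each kind of root.
\begin{itemize}
\item Root at a free port and add one vertex. Given $\Pi$, the colour and message of the root have law $\Pi$, and they also have the law of the output of the recursion. So $\Pi$ is almost surely a fixed point for $\nu'$, where we use $\Pi$ on matched ports and trivial messages on the others.
\item Root at a free port and use an arbitrary depth. Then \eqref{e:good} gives $\E\sum_k\chi_k(\Pi)<\infty$. So $\Pi$ is almost surely stable.
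\item Root at a vertex, and then at an edge. This gives $\lim(\mathsf a-\mathsf b)/N=\E\,\mathsf B(\Pi)+F(\nu')+O(\gamma)$. The error comes from the colours of the free ports.
\end{itemize}
Lemma \ref{l:first}, applied to $\nu'$, now gives $\mathsf s(\nu)\le F(\nu)+R+o_\gamma(1)$. Let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:graph}]
Suppose that $\E\Phi^*\to\phi$ in some model. It suffices to show that $\liminf\E\Phi^*\ge\phi$ in every model. Take $\nu$ from Lemma \ref{l:markov}. By Lemma \ref{l:std}(4), we may assume that the second model admits coloured matchings with frequencies tending to $\nu$. Let $(G,c)$ be uniform among those with such prescribed frequencies. By \eqref{e:F} and Lemma \ref{l:cavity},
\[
H(G)\ge\log|\sG_n|-\eps n-o(n).
\]
By Lemma \ref{l:std}(3), this random $G$ satisfies $\Phi^*(G)\ge\phi-2\eps$ with probability tending to $1$. So for large $n$ the same event has uniform probability at least $e^{-2\eps n}$. Lemma \ref{l:std}(2) gives $\E\Phi^*\ge\phi-O(\sqrt\eps)$. Let $\eps\to0$.
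\end{proof}

\section{The filling length of random hyperbolic surfaces}\label{s:random}

\subsection{From graphs to surfaces}
Let $Y$ be a decorated surface with an ideal triangulation. Number the triangles at random, and number the sides of each triangle in a random way compatible with the orientation. The dual graph $G$ is a matching whose edges carry the labels $\ell_e$.

For $\eps=2^{-m}$, cut $[-1/\eps,1/\eps)$ into intervals of length $\eps$. These intervals and the two remaining rays are the \emph{$\eps$-cells}. The \emph{$\eps$-type} of a port lists the cells of the five edges of the two adjacent triangles, in a fixed order. The $\eps$-type of a vertex consists of the types of its three ports, so it lists the cells of nine edges.

\begin{proposition}\label{p:criterion}
Let $X_j$ be random closed hyperbolic surfaces. Let $Y_j$ be obtained by removing $k_j$ points and uniformizing, and let it carry a decoration and an ideal triangulation with dual graph $G_j$. Assume the following.
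\begin{enumerate}
\item In probability, $k_j=o(|X_j|)$ and $G_j$ converges locally to a fixed law on labelled trees, whose triangles almost surely tile $\HH$ locally finitely.
\item For every $\eps$ and every objective on $\eps$-types, $\Phi^*(G_j)$ converges in probability to a constant.
\item $\lim_{b\to0}\limsup_j\prob\bigl(\min(\sys(X_j),\lambda_1(X_j))<b\bigr)=0$.
\end{enumerate}
Then $\Lm(X_j)/|X_j|$ and $\Ls(X_j)/|X_j|$ converge in probability to the same constant.
\end{proposition}

\begin{proof}
Countably many objectives are uniformly dense. So there are events of probability tending to $1$ on which all the convergences in (1) and (2) are uniform. Call a sequence of outcomes in these events \emph{good} if its indices tend to infinity and $\sys$ and $\lambda_1$ are bounded away from $0$. We show that good sequences are regular and imitate each other. By Theorem \ref{t:local} and $\Lm\le\Ls$, both ratios then have one and the same limit along all good sequences. In view of (3), this proves the proposition.

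\emph{Comparing $X$ with $Y$.} The inclusion $Y\to X$ does not increase lengths, and $|Y|-|X|=2\pi k=o(|X|)$. So the normalized area measures are close in total variation, and the norm of the derivative tends to $1$ at most points. At such a point, the lifted holomorphic map $\HH\to\HH$ is close to an isometry on a ball of any fixed radius. This follows from normal families and the equality case of the Schwarz--Pick lemma. Transporting patterns by the inclusion, we see that the closed and the punctured surfaces imitate each other. By (1), most balls of a fixed radius in $Y$ are embedded. The inclusion is injective, so the same holds in $X$. Thus good sequences are regular.

\emph{Comparing $Y$ with $Y'$.} Take two good sequences. Choose a large compact subset $K$ of the unit tangent bundle over a model ideal triangle, and partition it into finitely many small pieces. Encode a pattern on $Y$ by spins: the spin of a triangle records which pieces meet $P$ and which meet $B$. Decode spins into a pattern by taking a fixed point in each recorded piece.

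Fix a radius $\rho$. By (1), for most vectors the $\rho$-ball is covered by the copies of $K$ in triangles that lie at bounded graph distance and have bounded labels. The relative positions of these triangles depend continuously on the labels. This has two consequences, uniformly in the pattern and the spins. First, encoding and then decoding changes the local law by little. Second, for $r$ large and $\eps$ small, the local law of a decoded pattern is determined up to a small error by the empirical law of $r$-balls with $\eps$-types and spins.

Given patterns on the first sequence, pass to a subsequence along which these empirical laws converge. Let $\Phi$ be minus the distance to their limit. Then $\Phi^*\to0$ along the first sequence, and hence along the second by (2). Decoding optimal spins on the second sequence gives the required patterns.
\end{proof}

\subsection{Weil--Petersson random surfaces}
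Let $V_g$ be the volume of $\sM_g$. By \cite[Theorem 3.5]{Mi},
\begin{equation}\label{e:Vg}
V_g=(8\pi^2g/e)^{2g}e^{o(g)}.
\end{equation}
By \cite[Theorems 4.2 and 4.8]{Mi}, the systole is less than $b$ with probability $O(b^2)$, and $\lambda_1$ exceeds a positive constant with probability tending to $1$. This is condition (3) of Proposition \ref{p:criterion}. By \cite[Theorem 1]{Mo}, the proportion of the area with injectivity radius less than $\frac16\log g$ tends to $0$ in probability.

Put $\beta=(\log g)^{-2}$. Let $Y$ be $X$ punctured at a Poisson set of intensity $\beta$. The number $k$ of punctures is asymptotic to $\beta|X|$ in probability, so $k\log g=o(g)$. Decorate $Y$ by choosing the numbers $\log(\beta r_i)$ independently and uniformly in $[0,1/g]$. Let $(G,\ell)$ be the labelled dual graph of the Delaunay triangulation.

\begin{lemma}\label{l:poisson}
The graph $(G,\ell)$ converges locally in probability to the dual tree of the Delaunay triangulation of a Poisson process of intensity $2/\pi$ on $\R^2/\pm1$. The limiting triangles tile $\HH$ locally finitely.
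\end{lemma}

\begin{proof}
Let $o$ be a uniform point of $X$, with a uniform frame. With high probability the ball of radius $3\log(1/\beta)$ around it is embedded. To a puncture $p$ in this ball assign the vector $w$ that has the direction of $p$ and satisfies $|w|^2=\pi\beta e^{d(o,p)}$. In any bounded set these vectors converge to the stated Poisson process. It has on average $x$ points with $|w|^2\le x$.

Consider one of these punctures, and put $\rho=\frac12\log(1/\beta)$. With high probability no other puncture lies within $\rho$ of the segment $[o,p]$. Lift to the disk $\mathbb D$, with $p=0$. Along the segment, the metric of $Y$ is at least that of $\mathbb D\setminus\{0\}$. Within $\rho/2$ of $p$, it is at most that of the punctured ball of radius $\rho$ around $p$. At any other point of the segment, it is at most that of the ball of radius $\rho/2$ centred there. The integral of the difference of these bounds along the segment is $O(e^{-\rho/2}\log(1/\beta))=o(1)$.

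So in $Y$ the segment is within $o(1)$ of being length minimizing in its homotopy class. Its initial direction is therefore within $o(1)$ of that of the geodesic ray. In $\mathbb D\setminus\{0\}$ the horocycle through $z$ has length $2\pi/\log(1/|z|)$, and the same is true asymptotically in $Y$ as $z\to0$. At $z=o$ this expression is $(\pi+o(1))e^{d(o,p)}$. Hence the horoball of $\widetilde Y$ reached by the segment is at signed distance $\log(\pi\beta e^{d(o,p)})+o(1)$. Its vector is $w+o(1)$.

By unfolding, the mean number of all horoballs with $|w|^2\le x$, seen from a uniform point of $Y$, is $x\sum r_i/|Y|\to x$. The normalized area measures of $X$ and $Y$ are close in total variation. The horoballs already found account for the whole mean, so with high probability there are no others. Thus the horoballs converge to the Poisson process. Two independent base points give independent limits, because their balls are disjoint with high probability. So the empirical law converges in probability.

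In the limit, each triangle has a neighbour across each side, since the ellipses through two points sweep out infinite area on either side. If an edge $ww'$ meets a fixed disk of $\HH$, then the angle between $w$ and $w'$ is bounded below, and the parallelogram with vertices $\pm w,\pm w'$ is empty. The expected number of such pairs with $|w|,|w'|\ge\delta$ is finite for each $\delta>0$. So the triangles are locally finite, and they tile $\HH$. Each of them persists under small perturbations of the points. All ideal triangles have the same area, so the one containing a uniform point of $Y$ is a uniform vertex of $G$. The local convergence follows.
\end{proof}

Let $H_9^\eps$ and $H_5^\eps$ be the entropies of the $\eps$-types of a vertex and of a port in the limiting tree.

\begin{lemma}\label{l:entropy}
As $\eps\to0$, we have $H^\eps_9-\frac32H^\eps_5+\frac32\log\eps\to\frac12\log(\pi^2/6)$.
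\end{lemma}

\begin{proof}
Consider the polygon formed by a fixed finite subtree containing the root. For a boundary side $e$, take $x$ and $\theta_e$ from \eqref{e:sine} in the adjacent triangle of the polygon. Put
\[
z_e=\tfrac2\pi\,\lambda_e\,e^{-x\theta_e/\pi}.
\]
For two vectors, Lebesgue measure is a constant multiple of Haar measure times $\lambda^2d\ell$. A further vector joined by sides $\lambda_1,\lambda_2$ to a side $\lambda_0$ contributes the factor $(\lambda_1\lambda_2/\lambda_0)\,d\ell_1\,d\ell_2$.

The ellipses of two adjacent triangles are nested on either side of their common edge. So the union of all the ellipses consists of one sector for each boundary side $e$, of Poisson mass $x\theta_e/\pi$. By the Mecke formula, the labels of the polygon have density $Z^{-1}\prod_ez_e$ on the set where the Delaunay conditions hold. The product is over the boundary sides, and $Z$ does not depend on the subtree.

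For one triangle, the map $(\log x,\theta_1,\theta_2)\mapsto(\ell_1,\ell_2,\ell_3)$ has Jacobian $\sum_{i<j}\cot\theta_i\cot\theta_j=1$. Hence
\[
Z=\frac8{\pi^3}\int_0^\infty x^2e^{-x}dx\iint\sin\theta_1\sin\theta_2\sin\theta_3\,d\theta_1d\theta_2=\frac8{\pi^3}\cdot2\cdot\frac{3\pi}8=\frac6{\pi^2}.
\]
This formula also shows that the labels have exponential tails.

All the $z_e$ have the same law, since the tree is a local limit of finite graphs. So the nine labels around a vertex have differential entropy $\log Z-6\,\E\log z_e$, and the five labels around a port have differential entropy $\log Z-4\,\E\log z_e$. These are the limits of $H_9^\eps+9\log\eps$ and $H_5^\eps+5\log\eps$. The first minus $\frac32$ times the second is $-\frac12\log Z$.
\end{proof}

\begin{lemma}\label{l:density}
Fix $b>0$. On the event that $\sys(X)\ge b$ and $k\le2\beta|X|$, the law of $(G,\ell)$ has density at most
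\[
e^{o(g)}\frac{2^n}{3^n\,n!\,V_g}
\]
with respect to counting measure times $\prod d\ell_e$. Here $n=4g-4+2k$.
\end{lemma}

\begin{proof}
We claim that on this event the volume form of $\sM_{g,k}$ is at least $C^{-k}dX\,dp_1\cdots dp_k$. Here $dX$ is the volume form of $\sM_g$, $dp_i$ is area on $X$, and $C=C(b)$.

Up to a universal factor, the Weil--Petersson cometric is $\int|\varphi|^2/\rho_Y$ on quadratic differentials with at most simple poles at the punctures, where $\rho_Y$ is the area density. We have $\rho_Y\ge\rho_X$. So an orthonormal basis of the holomorphic quadratic differentials of $X$ has norms at most $1$ on $Y$.

For a puncture $p$, let $\varphi_p$ be the Poincar\'e series of $dz^2/z$, in a disk coordinate on $\widetilde X$ centred at a lift of $p$. It has one pole, of unit residue, and $\int_X|\varphi_p|\le2\pi$. The lifts of $p$ are $b$-separated, so $|\varphi_p|\le C\rho_X/\min(1,d(\cdot,p))$. Comparing $\rho_Y$ with the metric of the punctured disk gives $|\varphi_p|\le C\rho_Y$. Hence $\varphi_p$ has norm at most $C$.

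These differentials form a basis of the cotangent space. The volume element of this basis is $e^{O(k)}dX\,dp_1\cdots dp_k$, because $\varphi_p$ pairs with a displacement of $p$ through its residue. Hadamard's inequality bounds its Gram determinant by $C^k$. This proves the claim.

The Poisson set has density $e^{-\beta|X|}\beta^k\le1$ on unordered $k$-tuples. The decoration has density $g^k=e^{o(g)}$ with respect to $\prod d\log r_i$. Each numbering has probability $1/(3^nn!)$. It remains to apply \eqref{e:penner}.
\end{proof}

The next lemma controls the unbounded cells. Its use of the triangle inequality follows Grushevsky \cite{Gr}.

\begin{lemma}\label{l:cell}
Fix a connected $G$ and $\eps$-types whose frequencies are within $o(1)$ of their limits. The labels $\ell$ that have these types and can arise in our construction with $k\le2\beta|X|$ have Lebesgue measure at most $\eps^{3n/2}e^{o_\eps(1)n+o(n)}$.
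\end{lemma}

\begin{proof}
Let $E_+$ and $E_-$ be the sets of edges whose labels lie in the upper and the lower ray. They have at most $\delta n$ elements, where $\delta=O(e^{-c/\eps})$. The other edges contribute at most $\eps^{3n/2-2\delta n}$.

The horocyclic arcs of a triangle have total length at least $\sum1/\lambda_i$. So $\sum_ee^{-\ell_e}\le\sum r_i\le Cn$, and in particular $\sum_{E_-}|\ell_e|\le Cn$. Thus $E_-$ contributes at most $(Cn)^{|E_-|}/|E_-|!=e^{o_\eps(1)n}$.

We show that $E_+$ contributes at most $C^{|E_+|}$ when the other labels are fixed. A self-folded triangle with $\lambda$-lengths $a,a,c$ has $1/\beta\le c/a^2\le2/a$, so it has no side in $E_+$. In every triangle that meets $E_+$, the longest side lies in $E_+$. Fix which side this is, in one of at most $9^{|E_+|}$ ways. Fix also the integer parts $m_e$ of the labels.

Suppose that such a triangle $\Delta$ has $\lambda$-lengths $a\ge b\ge c$. Then $a\in[b,b+c]$. Given $b$ and $c$, this confines $\log a$ to an interval of length at most $Ce^{-\operatorname{osc}\Delta}$, where $\operatorname{osc}\Delta$ is the oscillation of $m_e$ on $\Delta$. Integrate in an order in which the longest side of each triangle is integrated before its other sides. An edge is longest in at most two triangles, so the volume is at most $C^{|E_+|}\prod_\Delta e^{-\operatorname{osc}\Delta/2}$.

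Since $G$ is connected, we can give each $e\in E_+$ a parent $e'$ in a common triangle, so as to form a forest rooted outside $E_+$. Each triangle is used at most twice. The product is therefore at most $\prod_{e\in E_+}e^{-|m_e-m_{e'}|/4}$. Its sum over the integers $m_e$ is at most $C^{|E_+|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:WP}]
We have verified conditions (1) and (3) of Proposition \ref{p:criterion}. For (2), fix an objective $\Phi$ on $\eps_0$-types and $\delta>0$. For $\eps\le\eps_0$, the limiting law of the $\eps$-types is a scheme, and $\Phi$ is an objective for it. Let $\phi_\eps$ be the number given by Proposition \ref{p:graph}.

Consider any assignment of $\eps$-types with frequencies within $o(1)$ of the limit. By Lemma \ref{l:std}(2), the proportion of its matchings with $|\Phi^*-\phi_\eps|>\delta$ is at most $2e^{-c\delta^2n}$. Here $c>0$ depends on $\Phi$ but not on $\eps$. By \eqref{e:F}, applied to the scheme with one type, the total number of pairs consisting of such an assignment and a matching is
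\[
(3n-1)!!\,\exp\bigl(n(H_9^\eps-\tfrac32H_5^\eps)+o(n)\bigr).
\]

Now combine Lemmas \ref{l:entropy}, \ref{l:density} and \ref{l:cell}. On the event of Lemma \ref{l:density}, the probability that $G$ has $n$ vertices, has such frequencies, and satisfies $|\Phi^*(G)-\phi_\eps|>\delta$ is at most
\[
\frac{2^n(3n-1)!!}{3^n\,n!\,V_g}\Bigl(\frac{\pi^2}6\Bigr)^{n/2}\exp\bigl((o_\eps(1)-c\delta^2)n+o(n)\bigr).
\]
By Stirling's formula, the factor in front of the exponential is $(2\pi^2n/e)^{n/2}e^{o(n)}/V_g$. Since $n=4g+o(g/\log g)$, it equals $e^{o(n)}$ by \eqref{e:Vg}. So for small $\eps$ the bound is exponentially small, even after summing over $n$.

Using Lemma \ref{l:poisson} and letting $b\to0$, we conclude that $|\Phi^*(G)-\phi_\eps|\le\delta$ with probability tending to $1$. As $\delta$ is arbitrary, $\Phi^*(G)$ converges in probability to a constant. This is condition (2).

By Proposition \ref{p:criterion}, $\Lm/g$ and $\Ls/g$ converge in probability to one constant $c_{\mathrm{WP}}$. Its lower bound comes from \cite{GWWa}. Proposition \ref{p:16} gives $c_{\mathrm{WP}}\le4\pi\cdot\frac4\pi=16$. By \cite[Theorem 1.3]{GWWu} every moment of $\Lm/g$ is bounded. So its powers are uniformly integrable, and the moments converge.
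\end{proof}

\subsection{Brooks--Makover random surfaces}

\begin{proof}[Proof of Theorem \ref{t:BM}]
Take $X=S_C$ and $Y=S_O$, with the defining triangulation and all $\lambda$-lengths equal to $1$. The dual graph is a uniform matching on $n=2N$ vertices of a single type. It converges locally to the cubic tree, whose triangles form the Farey tiling.

A cusp with few corners gives a short cycle, and there are $6N$ corners in all. So the number of cusps is $o(N)$ and $|S_C|=(2\pi+o(1))N$, in probability. This gives condition (1) of Proposition \ref{p:criterion}. Condition (2) follows from Proposition \ref{p:graph} and Lemma \ref{l:std}(2). By \cite[Theorem 2.2]{BM}, the systole and $\lambda_1$ of $S_C$ exceed a positive constant with probability tending to $1$, which gives condition (3).

Hence $\Lm/N$ and $\Ls/N$ converge in probability to one constant $c_{\mathrm{BM}}$. The genus is $(\frac12+o(1))N$, so \cite{GWWa} gives $c_{\mathrm{BM}}\ge4\arccosh\sqrt2$. The bound $c_{\mathrm{BM}}\le6$ follows from \cite[Theorem 1.4]{GWWu}.
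\end{proof}

\begin{thebibliography}{DCELU}

\bibitem[ASS]{ASS} M. Aizenman, R. Sims and S. Starr, \emph{Extended variational principle for the Sherrington--Kirkpatrick spin-glass model}, Phys. Rev. B 68 (2003).

\bibitem[AB]{AB} D. Aldous and A. Bandyopadhyay, \emph{A survey of max-type recursive distributional equations}, Ann. Appl. Probab. 15 (2005).

\bibitem[BBS]{BBS} \'A. Backhausz, C. Bordenave and B. Szegedy, \emph{Typicality and entropy of processes on infinite trees}, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022).

\bibitem[BGT]{BGT} M. Bayati, D. Gamarnik and P. Tetali, \emph{Combinatorial approach to the interpolation method and scaling limits in sparse random graphs}, Ann. Probab. 41 (2013).

\bibitem[BC]{BC} C. Bordenave and P. Caputo, \emph{Large deviations of empirical neighborhood distribution in sparse random graphs}, Probab. Theory Related Fields 163 (2015).

\bibitem[Bo]{Bo} L. Bowen, \emph{The ergodic theory of free group actions: entropy and the $f$-invariant}, Groups Geom. Dyn. 4 (2010).

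\bibitem[BM]{BM} R. Brooks and E. Makover, \emph{Random construction of Riemann surfaces}, J. Differential Geom. 68 (2004).

\bibitem[BuC]{BuC} T. Budd and N. Curien, \emph{Random punctured hyperbolic surfaces \& the Brownian sphere}, arXiv:2508.18792.

\bibitem[BCP]{BCP} T. Budzinski, N. Curien and B. Petri, \emph{On Cheeger constants of hyperbolic surfaces}, arXiv:2207.00469.

\bibitem[CKPZ]{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, \emph{Information-theoretic thresholds from the cavity method}, Adv. Math. 333 (2018).

\bibitem[DCELU]{DCELU} M. D'Achille, N. Curien, N. Enriquez, R. Lyons and M. \"Unel, \emph{Ideal Poisson--Voronoi tessellations on hyperbolic spaces}, arXiv:2303.16831.

\bibitem[DS]{DS} B. Dozier and J. Sapir, \emph{Counting geodesics on expander surfaces}, arXiv:2304.07938.

\bibitem[GWWa]{GWWa} Y. Gao, J. Wang and Z. Wang, \emph{Shortest filling geodesics on hyperbolic surfaces}, preprint, 2025.

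\bibitem[GWWu]{GWWu} Y. Gao, Z. Wang and Y. Wu, \emph{Asymptotics of shortest filling closed multi-geodesics}, arXiv:2508.17566.

\bibitem[Gr]{Gr} S. Grushevsky, \emph{An explicit upper bound for Weil--Petersson volumes of the moduli spaces of punctured Riemann surfaces}, Math. Ann. 321 (2001).

\bibitem[HLS]{HLS} H. Hatami, L. Lov\'asz and B. Szegedy, \emph{Limits of locally--globally convergent graph sequences}, Geom. Funct. Anal. 24 (2014).

\bibitem[Ke]{Ke} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).

\bibitem[Mar]{Mar} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32 (1986).

\bibitem[Mat]{Mat} C. Matheus, \emph{Some quantitative versions of Ratner's mixing estimates}, Bull. Braz. Math. Soc. 44 (2013).

\bibitem[Mi]{Mi} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

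\bibitem[Mo]{Mo} L. Monk, \emph{Benjamini--Schramm convergence and spectra of random hyperbolic surfaces of high genus}, Anal. PDE 15 (2022).

\bibitem[Mon]{Mon} A. Montanari, \emph{Estimating random variables from random sparse observations}, Eur. Trans. Telecommun. 19 (2008).

\bibitem[P1]{P1} R. Penner, \emph{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. 113 (1987).

\bibitem[P2]{P2} R. Penner, \emph{Weil--Petersson volumes}, J. Differential Geom. 35 (1992).

\bibitem[Sa]{Sa} J. Salez, \emph{The interpolation method for random graphs with prescribed degrees}, Combin. Probab. Comput. 25 (2016).

\bibitem[Th]{Th} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

\bibitem[WX]{WX} Y. Wu and Y. Xue, \emph{Prime geodesic theorem and closed geodesics for large genus}, J. Eur. Math. Soc. (2025), arXiv:2209.10415.

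\end{thebibliography}
\end{document}
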